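\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ubdim}{\overline{dim}_B}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Attractors of uncountable families of similarities have non-empty interior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the attractor of a compact family $\Phi$ of contracting similarities of $\R$, and suppose that $X$ is not a point. Hochman proved that $\dim X=1$ when $\dim\Phi>0$, and the recent solution of the exact overlaps conjecture extends this to uncountable $\Phi$. We prove that if $\Phi$ is uncountable then $X$ contains an interval, which answers a question of Hochman. We also determine the weakest bi-Lipschitz invariant hypothesis on $\Phi$ that gives this conclusion, or even $\dim X=1$: the family should contain arbitrarily many stages of the construction of a Cantor set. In particular, it is not enough for $\Phi$ to be infinite, which answers a second question of Hochman. The result on the interior holds in $\R^d$ when the linear parts act irreducibly. The proof is elementary, and rests on a strategy in a combinatorial game.
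\end{abstract}

\section{Introduction}

\subsection{The interior of attractors of compact families}

Write $\mathcal{S}_d$ for the semigroup of contracting similarities of $\R^d$, and $\mathcal{S}=\mathcal{S}_1$. We measure distances in $\mathcal{S}_d$ with any norm on the space of affine maps. A non-empty compact family $\Phi\subseteq\mathcal{S}_d$ determines a unique non-empty compact set $X$, its attractor, such that
\[
X=\bigcup_{\varphi\in\Phi}\varphi(X).
\]
The attractor is a point exactly when the maps have a common fixed point. In the following discussion $d=1$ and this case is excluded.

Hochman \cite[Theorem 2]{Hochman} proved that if $\Phi$ has positive Hausdorff dimension then $\dim X=1$. He conjectured that it suffices for $\Phi$ to be uncountable, and reduced this to the exact overlaps conjecture \cite[Conjecture 1 and Theorem 1]{Hochman}. The case of a common contraction ratio was proved by D.-J.~Feng and M.~Wu, as reported in \cite{SimonXiao}. The exact overlaps conjecture on the line has now been proved, independently by OpenAI \cite{OpenAI} and by Kittle and Kogler \cite{KittleKogler}, so $\dim X=1$ is known for every uncountable $\Phi$.

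Hochman also asked whether $X$ must then have positive Lebesgue measure, or non-empty interior \cite[Section 1.1]{Hochman}. Here less was known. Mantica and Peirone \cite{ManticaPeirone} showed that $X$ is a finite union of intervals when the maps have a common ratio and their fixed points form a sufficiently regular Cantor set. Cheong, Pham and Shen \cite{CPS} recently obtained non-empty interior when $\dim\Phi>1$. We answer both questions in full.

\begin{theorem}\label{thm:main}
Let $\Phi\subseteq\mathcal{S}$ be compact and uncountable. If its attractor is not a point, then it contains an interval.
\end{theorem}

For example, $T+\lambda T+\lambda^2T+\cdots$ contains an interval for every Cantor set $T\subseteq\R$, however thin, and every $0<\lambda<1$. Since an attractor is a union of arbitrarily small copies of itself, the attractor in Theorem \ref{thm:main} is the closure of its interior. The theorem also restricts the self-embeddings of an arbitrary compact set.

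\begin{corollary}\label{cor:embeddings}
Let $Y\subseteq\R$ be non-empty, compact and nowhere dense. Then the contracting similarities that map $Y$ into itself either form a countable set or have a common fixed point.
\end{corollary}

In particular, a nowhere dense self-similar subset of $\R$ contains only countably many similar copies of itself. No separation condition is needed.

\subsection{How large must the family be?}

Problem 1 of \cite{Hochman} asks whether $\dim X=1$ as soon as $\Phi$ is infinite. The answer is negative, even for maps with rational coefficients. We shall see that the compact family
\begin{equation}\label{eq:example}
\{x\mapsto x/5\}\cup\{x\mapsto x/5+5^{-n}\,:\,n\geq1\}
\end{equation}
has an attractor of dimension at most $\log4/\log5$. The dividing line between this example and Theorem \ref{thm:main} can be described exactly.

\begin{definition}
A \emph{$\theta$-scheme of depth $L$} in a metric space $T$ is a family of non-empty sets $C_w\subseteq T$, indexed by the binary words $w$ of length at most $L$, such that whenever $|w|<L$,
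\[
C_{w0}\cup C_{w1}\subseteq C_w,\qquad
\gamma_w:=\dist(C_{w0},C_{w1})>0,
\]
and both $C_{w0}$ and $C_{w1}$ have diameter at most $\theta\gamma_w$. A \emph{scheme} is a $\frac14$-scheme. We say that $T$ has \emph{infinite depth} if it contains schemes of every depth, and \emph{finite depth} otherwise.
\end{definition}

Infinite depth is preserved by bi-Lipschitz maps. A compact subset of a Euclidean space has infinite depth if it is uncountable, or more generally if all of its finite Cantor--Bendixson derivatives are non-empty (Lemma \ref{lem:depth}). The same is true if it has positive Assouad dimension (Section \ref{sub:addresses}), as $\{0,1,\frac12,\frac13,\ldots\}$ does.

\begin{theorem}\label{thm:depth}
\textup{(a)} If $\Phi\subseteq\mathcal{S}$ is compact and has infinite depth, then its attractor is a point or contains an interval.

\textup{(b)} Let $T$ be a compact subset of a Euclidean space, with at least two points and of finite depth. For every $\varepsilon>0$ there is a family $\Phi\subseteq\mathcal{S}$, bi-Lipschitz equivalent to $T$, whose attractor is not a point and has upper box dimension less than $\varepsilon$.
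\end{theorem}

Thus no weaker bi-Lipschitz invariant hypothesis can replace infinite depth in (a), even if one asks only for dimension one.

\subsection{Higher dimensions}

Call $\Phi\subseteq\mathcal{S}_d$ \emph{irreducible} if $\{0\}$ and $\R^d$ are the only subspaces invariant under the linear parts of all its elements. This is automatic for $d=1$, so the next theorem contains Theorems \ref{thm:main} and \ref{thm:depth}(a).

\begin{theorem}\label{thm:Rd}
Let $\Phi\subseteq\mathcal{S}_d$ be compact, irreducible and of infinite depth, and suppose that its attractor $X$ is not a point. Then $X$ has non-empty interior, and so does the attractor of some finite subfamily of $\Phi$.
\end{theorem}

Irreducibility cannot be omitted: the maps $x\mapsto x/3+t$ with $t\in[0,1]\times\{0,1\}$ generate the product of an interval and a Cantor set. For comparison, \cite{CPS} obtains interior in $\R^d$ without irreducibility, under the hypothesis $\dim\Phi>1+d(d-1)/2$.

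\subsection{The role of a combinatorial game}

We describe the idea informally for $X=T+\lambda T+\lambda^2T+\cdots$. Given a target $y$, we want to adjust the digits $t_a\in T$ until $\sum_a\lambda^at_a=y$. Moving $t_a$ to another point of $T$ at distance $\lambda^D$ changes the sum by $\lambda^{a+D}$. If for every $n$ we have a large constant number $M$ of optional moves of size about $\lambda^n$, then a greedy algorithm reaches every $y$ in an interval. A similar principle shows that sums of many copies of a self-similar set have interior, see e.g.\ \cite{FengWu}.

A scheme of depth $\ell$ in $T$ lets each digit make $\ell$ successive binary choices, at finer and finer scales. So on average there are $\ell$ moves per scale, and $\ell$ is as large as we like. That different positions contribute to the same scale is also the basis of the variance summation argument in \cite{KittleKogler}. An average supply is enough when one wants dimension, but the greedy algorithm needs a supply at \emph{every} scale. The difficulty is that the scale of a digit's next move depends on its previous choices, and these were dictated by $y$.

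We therefore treat $y$ as an opponent, who controls $M$ moves at each scale while we control the rest. If all choices were random, a small proportion of the scales would be short of moves. We keep some digits in reserve to cover these, and show that the reserves are very unlikely to run out. We then pass from random play to play against an opponent by the method of conditional expectations of Erd\H{o}s and Selfridge \cite{ErdosSelfridge}. The key point is that, if the scales in the scheme are chosen suitably, the conditional expectation is an \emph{affine} function of the choices made at any one scale. Our choices can then offset those of the opponent. The pattern of a random phase followed by a repair phase is familiar from Beck's algorithmic local lemma \cite{Beck}. We use no results from the papers mentioned above.

\subsection{Organization of the paper}

Section \ref{sec:schemes} collects simple facts about schemes. In Section \ref{sec:game} we define the game and construct the strategy. In Section \ref{sec:systems} we find, inside any set of infinite depth, a finite configuration on which the game can be played. Theorem \ref{thm:Rd} and Corollary \ref{cor:embeddings} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:depth}(b) in Section \ref{sec:finite}. Section \ref{sec:open} mentions two questions that we leave open.

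\section{Schemes and depth}\label{sec:schemes}

\subsection{Sub-schemes}

For binary words we write $w\preceq v$ if $w$ is a prefix of $v$, and $w\prec v$ if it is a proper prefix. The empty word is $\emptyset$. In a $\theta$-scheme with $\theta\leq\frac14$, for $b\in\{0,1\}$ we have
\[
\diam C_{wb}\leq\theta\gamma_w\leq\theta\diam C_w,
\]
so both the diameters and the gaps $\gamma_w$ shrink by at least a factor $\theta$ at each step. Also
\begin{equation}\label{eq:gap}
\gamma_w\leq \dist(x,y)\leq2\gamma_w\qquad(x\in C_{w0},\ y\in C_{w1}).
\end{equation}
An \emph{embedding of depth $n$} is a map $\iota:\{0,1\}^{\leq n}\to\{0,1\}^{\leq L}$ with $\iota(v)b\preceq\iota(vb)$ for all $|v|<n$ and $b\in\{0,1\}$. If $(C_w)$ is a $\theta$-scheme, so is $(C_{\iota(v)})$.

\begin{lemma}\label{lem:depth}
A space of infinite depth contains $\theta$-schemes of every depth for every $\theta>0$. Infinite depth is a bi-Lipschitz invariant. A compact space whose finite Cantor--Bendixson derivatives $T^{(n)}$ are all non-empty, in particular an uncountable one, has infinite depth.
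\end{lemma}

\begin{proof}
The embedding given by $\iota(\emptyset)=\emptyset$ and $\iota(vb)=\iota(v)b0^{k-1}$ turns a scheme of depth $kn$ into a $4^{-k}$-scheme of depth $n$. A map with bi-Lipschitz constant $c$ takes $\theta$-schemes to $c^2\theta$-schemes. This gives the first two statements.

For the third, we show by induction that every neighborhood of a point of $T^{(n)}$ contains a scheme of depth $n$. This is trivial for $n=0$. If $x\in T^{(n+1)}$, there is $y\in T^{(n)}$ at arbitrarily small distance $\rho>0$ from $x$. The balls of radius $\rho/10$ around $x$ and $y$ contain schemes of depth $n$, have diameter at most $\rho/5$, and are at least $4\rho/5$ apart. Together they give a scheme of depth $n+1$.
\end{proof}

\subsection{Aligned schemes}

We use the following standard Ramsey property of trees.

\begin{lemma}\label{lem:ramsey}
Color the words of length less than $L$ with finitely many colors. Let $n_c$ be the largest depth $n$ of an embedding that sends all words of length less than $n$ to words of color $c$. Then $\sum_cn_c\geq L$.
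\end{lemma}

\begin{proof}
We use induction on $L$. Let $(n^0_c)$ and $(n^1_c)$ be the corresponding vectors for the two subtrees below the root. Each has sum at least $L-1$, and $n_c\geq\max\{n_c^0,n_c^1\}$. If the two vectors differ we are done. If they agree, then $n_c\geq n^0_c+1$ for the color $c$ of the root.
\end{proof}

A scheme of depth $L$ in a normed space is \emph{$\varepsilon$-aligned} with a unit vector $f$ if
\[
\left|\frac{y-x}{|y-x|}-f\right|\leq\varepsilon\qquad(|w|<L,\ x\in C_{w0},\ y\in C_{w1}).
\]

\begin{lemma}\label{lem:direction}
Let $T$ be a bounded set of infinite depth in a finite-dimensional normed space. There is a unit vector $f$ such that, for all $\varepsilon>0$ and $L$, the set $T$ contains a scheme of depth $L$ which is $\varepsilon$-aligned with $f$ and has $\diam C_\emptyset\leq1$.
\end{lemma}

\begin{proof}
In a $\theta$-scheme, the vectors $y-x$ belonging to a given $w$ have norm at least $\gamma_w$ and differ by at most $2\theta\gamma_w$. Their normalizations therefore differ by at most $4\theta$. Fix a finite $\theta$-net of the unit sphere, and color $w$ by a point of the net within $5\theta$ of all these normalizations. Starting from a deep enough $\theta$-scheme, Lemma \ref{lem:ramsey} gives a scheme of depth at least $1/\theta$ that is $5\theta$-aligned with some $f_\theta$. Let $f$ be a limit point of $f_\theta$ as $\theta\to0$. To make the diameter at most $1$, pass to the part of the scheme below a word $w$ with $4^{-|w|}\diam T\leq1$.
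\end{proof}

\section{The game}\label{sec:game}

This section is purely combinatorial.

\subsection{The rules}\label{sub:rules}

Fix positive integers $\ell$ and $N$. Let $V=\{0,1\}^{<\ell}$, let $I$ be a set of $N$ further symbols, and let $J=V\sqcup I$ be the set of \emph{labels}. Put $m=|J|$ and fix a bijection $\pi:J\to\{0,\ldots,m-1\}$. For an integer $G\geq1$, a vector $D=(D_j)_{j\in J}$ of positive integers is \emph{$G$-admissible} if
\begin{description}
\item[(D1)] $D_w<D_v$ for all $w\prec v$ in $V$;
\item[(D2)] $|k\cdot D|\geq G$ for every non-zero $k\in\{-6,\ldots,6\}^J$;
\item[(D3)] $D_j\equiv6^{\pi(j)}\pmod{6^m}$ for all $j\in J$.
\end{description}

At each \emph{location} $a=0,1,2,\ldots$ there are three \emph{main tokens} and three \emph{reserve tokens}. At certain times a token is \emph{due}, and it then receives a bit.
\begin{itemize}
\item A main token at $a$ starts in state $\emptyset$. When in state $v\in V$, it is next due at time $a+D_v$, with label $v$. On receiving the bit $b$ it passes to state $vb$. It retires when its state has length $\ell$.
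\item A reserve token at $a$ is due at each time $a+D_i$, $i\in I$, with label $i$, until it receives the bit $1$. It then retires.
\end{itemize}
There are two players, Supplier and Chooser. At each time $n=0,1,2,\ldots$, Supplier \emph{offers} some of the tokens that are due, and she assigns bits to the others. Chooser then assigns bits to the offered tokens.

\begin{proposition}\label{prop:game}
For every integer $M\geq1$ there are $\ell$ and $N$ with the following property. For every $G$ and every $G$-admissible $D$, Supplier has a strategy such that, however Chooser plays,
\begin{enumerate}
\item[\textup{(i)}] she offers at least $M$ tokens at every time $n\geq5\sum_jD_j$;
\item[\textup{(ii)}] the tokens due at time $n$, their labels, her offer and her bits are determined by Chooser's bits at times $\leq n-G$.
\end{enumerate}
\end{proposition}

For the rest of the section we take
\[
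\ell=32\cdot24^4M,\qquad N=4|V|.
\]
Note that $\ell\geq8M$ and $N/4\geq M$.

\subsection{Boards}

Let $Q=\{0,\ldots,5\}^J$ and $\overline Q=\{0,\ldots,6\}^J$, and let $(e_j)$ be the standard basis of $\Z^J$. A \emph{board} with base $\beta\geq0$ consists of one main token and one reserve token at each location $\beta+z\cdot D$, $z\in Q$. We refer to these tokens by $z$. They can be due only at times $\beta+t\cdot D$ with $t\in\overline Q$. By (D2), distinct $t$ give times at least $G$ apart, and we refer to these times by $t$. With this convention, a token of the board that is due at time $t$ with label $j$ is the token $t-e_j$.

Call a time $t$ \emph{inner} if $t\in Q$ and
\begin{equation}\label{eq:inner}
\sum_{v\in V\,:\,t_v\geq1}2^{-|v|}\geq\frac\ell2,\qquad
\#\{i\in I\,:\,t_i\geq1\}\geq\frac N2.
\end{equation}

\begin{lemma}\label{lem:board}
In the game played with the tokens of a single board, Supplier has a strategy that offers $M$ tokens at every inner time.
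\end{lemma}

We prove this in the next two subsections.

\subsection{Random play}

Let $\sigma=(\sigma(z,v))_{z\in Q,v\in V}$ be independent uniform bits, and let the main token $z$ receive the bit $\sigma(z,v)$ if it reaches state $v$. Let $Z_t$ be the number of main tokens due at time $t$. For $t\in Q$,
\[
Z_t=\sum_{v\in V\,:\,t_v\geq1}1_{\{\text{the main token }t-e_v\text{ reaches state }v\}}.
\]
The summands involve different tokens, so they are independent, and their means are $2^{-|v|}$. Call $t$ \emph{poor} if it is inner and $Z_t<2M$. For inner $t$ we have $\mathbb{E}Z_t\geq\ell/2\geq4M$, and $\operatorname{Var}Z_t\leq\mathbb{E}Z_t$. Chebyshev's inequality gives
\begin{equation}\label{eq:poor}
\mathbb{P}(t\text{ is poor})\leq\frac4{\mathbb{E}Z_t}\leq\frac8\ell.
\end{equation}

A \emph{fiber} is a subset of $Q$ obtained by fixing the $V$-coordinates. Distinct times in a fiber have different $I$-coordinates, so they involve disjoint sets of main tokens. Hence, within a fiber, the events that the various times are poor are independent.

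We allocate reserve tokens to poor times as follows. For each $t\in Q$ choose a uniformly random ordering $<_t$ of $I$, independently of each other and of $\sigma$. In each fiber, go through the times chronologically. At a poor time $t$, consider those $i\in I$ for which $t_i\geq1$ and the reserve token $t-e_i$ has not yet been taken. If there are fewer than $N/4$ of them, we say that the fiber \emph{fails} at $t$, and the procedure stops in this fiber. Otherwise we \emph{take} the tokens $t-e_i$ for the first $M$ such $i$ in the ordering $<_t$. These tokens lie in the fiber of $t$, so different fibers do not interact.

\begin{lemma}\label{lem:random}
The expected number of fibers that fail is less than $1$.
\end{lemma}

\begin{proof}
Let $s\in Q$, and condition on which of the earlier times in its fiber are poor and on their orderings. By \eqref{eq:poor} and independence, the conditional probability that a given reserve token is taken at time $s$ is at most
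\[
p=\frac8\ell\cdot\frac{M}{N/4}=\frac1{24^4N}.
\]
Suppose that a fiber fails at $t$. Since $t$ is inner, more than $N/4$ of the tokens $t-e_i$ were taken earlier. So there are a set $S\subseteq I$ of size $N/4$ and labels $k(i)\in I\setminus\{i\}$, $i\in S$, such that the token $t-e_i$ was taken at time $t-e_i+e_{k(i)}$. These $N/4$ times are distinct and lie in the same fiber. For given $S$ and $k(\cdot)$, successive conditioning therefore bounds the probability of this event by $p^{N/4}$. Thus failure at $t$ has probability at most
\[
2^NN^{N/4}p^{N/4}=12^{-N}.
\]
Summing over $t\in Q$ gives $6^{|V|+N}12^{-N}=(6/16)^{|V|}<1$.
\end{proof}

By the lemma we may fix the orderings $<_t$ so that the number $F(\sigma)$ of fibers that fail, now a function of $\sigma$ alone, satisfies $\mathbb{E}F<1$.

\subsection{Play against an opponent}

\begin{proof}[Proof of Lemma \ref{lem:board}]
During the game the players fill in the array $\sigma$. The entry $\sigma(z,w)$ is filled at time $z+e_w$. If the main token $z$ is then due, the entry is the bit it receives. If not, Supplier chooses the entry, and it has no effect on the game. Let $\Psi$ be the conditional expectation of $F$ given the entries filled so far, the remaining ones being independent and uniform. Initially $\Psi<1$.

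The entries filled at time $t\in\overline Q$ are $\sigma_w:=\sigma(t-e_w,w)$, for the $w\in V$ with $t-e_w\in Q$. We claim that filling them changes $\Psi$ by
\begin{equation}\label{eq:affine}
\sum_wc_w(2\sigma_w-1),
\end{equation}
where the real numbers $c_w$ depend only on the entries filled earlier.

Indeed, whether a given fiber fails depends only on which of its times are poor. This in turn depends only on the entries $\sigma(s-e_v,w)$ with $s$ in the fiber and $w\prec v$. If such an entry is filled at time $t$, then
\[
t-s=e_w-e_v.
\]
The $V$-coordinates of $s$ are the same throughout the fiber, and $w\neq v$, so this equation determines $w$. Hence the new conditional probability that this fiber fails depends on at most one of the bits $\sigma_w$, and so is an affine function of them. Summing over the fibers, the new value of $\Psi$ is an affine function of these bits. Its mean is the old value of $\Psi$, which proves the claim.

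Supplier plays as follows at time $t$. If $Z_t\geq2M$, she offers the $M$ due main tokens whose labels $w$ have the smallest values of $|c_w|$. If $Z_t<2M$, she offers no main token. In both cases she chooses every other $\sigma_w$ so that its term in \eqref{eq:affine} equals $-|c_w|$. Chooser controls either no terms, or $M$ terms which are dominated in absolute value by $M$ of hers. So $\Psi$ never increases.

She handles the reserve tokens by running the allocation procedure. She can do this because, by (D1), $Z_t$ depends only on entries filled before time $t$. She offers the reserve tokens that are taken at time $t$, and gives the bit $0$ to all other due reserve tokens. A token taken at time $t$ has so far received only zeros, so it is indeed due.

When the array is full, $F(\sigma)=\Psi<1$, so no fiber has failed. Hence she has offered $M$ reserve tokens at each poor time, and $M$ main tokens at each other inner time.
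\end{proof}

\subsection{Proof of Proposition \ref{prop:game}}

By (D3), the map $z\mapsto z\cdot D$ induces a bijection from $Q$ to $\Z/6^m\Z$. Put $E=1+6+\cdots+6^{m-1}$. For each $c\in\{0,2,4\}$, the sets
\[
\{\beta+z\cdot D\,:\,z\in Q\},\qquad\beta\equiv-cE\pmod{6^m},
\]
partition $\Z$. At every location, assign one main token and one reserve token to each of the three values of $c$. The sets above with $\beta\geq0$ then define boards with no tokens in common. Supplier follows Lemma \ref{lem:board} separately on each board, and always gives the bit $0$ to tokens that belong to no board. Property (ii) holds because the times of any one board are at least $G$ apart.

To prove (i), let $n\geq5\sum_jD_j$. For each $c$ write $n=\beta^c+t^c\cdot D$, with $t^c\in Q$ and $\beta^c\equiv-cE \pmod{6^m}$. Then $\beta^c\geq0$, and it suffices to show that some $t^c$ is inner.

The coordinate $t^c_j$ is the digit of $n+cE$ in place $\pi(j)$ in base $6$. If $n_j$ is the corresponding digit of $n$, then $t^c_j$ is congruent modulo $6$ to $n_j+c$ or to $n_j+c+1$, depending on the carry. So for each $j$ we have $t_j^c=0$ for at most one $c\in\{0,2,4\}$. Since $\sum_{v\in V}2^{-|v|}=\ell$ and $|I|=N$, each of the two inequalities in \eqref{eq:inner} fails for at most one $c$. For a remaining value of $c$, the time $t^c$ is inner.\qed

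\section{Finding the game in a set of infinite depth}\label{sec:systems}

Fix $\ell$ and $N$, and keep the notation of Section \ref{sub:rules}. Let $T$ be a subset of a normed space and $f$ a unit vector. A \emph{$(\lambda,G,\varepsilon)$-system in direction $f$} consists of a $G$-admissible vector $D$ and points $\varphi_j^0,\varphi_j^1\in T$, $j\in J$, such that
\begin{description}
\item[(S1)] $\varphi^0_{vb}=\varphi^b_v$ whenever $vb\in V$, and $\varphi^0_i=\varphi^0_\emptyset$ for all $i\in I$;
\item[(S2)] the numbers $\eta_j=|\varphi_j^1-\varphi_j^0|$ satisfy
\[
\lambda^{D_j+1}\leq\eta_j\leq2\lambda^{D_j},\qquad
\bigl|\eta_j^{-1}(\varphi_j^1-\varphi_j^0)-f\bigr|\leq\varepsilon.
\]
\end{description}
We think of every token as holding a point of $T$, initially $\varphi^0_\emptyset$. A token that receives the bit $1$ with label $j$ exchanges its point for $\varphi^1_j$, and the bit $0$ changes nothing. By (S1), a token that is due with label $j$ always holds $\varphi^0_j$.

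We cannot prescribe the distances that occur in $T$. We obtain the congruences (D3) by varying $\lambda$ instead, using the argument of the Kronecker--Weyl theorem.

\begin{proposition}\label{prop:systems}
Let $T$ and $f$ be as in Lemma \ref{lem:direction}. Given $\ell,N,G$, $\varepsilon>0$ and $0<\lambda_0<1$, there is $\lambda\in[\lambda_0^2,\lambda_0]$ such that $T$ contains a $(\lambda,G,\varepsilon)$-system in direction $f$ and one in direction $-f$.
\end{proposition}

\begin{proof}
Let $K$ be a large integer. Take a scheme as in Lemma \ref{lem:direction}, of depth large in terms of $K$ and $m$. Enumerate $I=\{i_1,\ldots,i_N\}$. We choose words $w_j$, $j\in J$, one at a time, subject to
\[
w_{i_k}0\preceq w_{i_{k+1}},\qquad w_{i_N}0\preceq w_\emptyset,\qquad w_vb\preceq w_{vb}.
\]
Put $\delta_j=-\ln\gamma_{w_j}\geq0$. Interchanging the symbols $0$ and $1$ in the scheme gives a scheme aligned with $-f$, and we then choose $m$ words in it in the same way. This gives a vector $\delta\in\R^{2m}$ in all. We claim that the choices can be made so that
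\begin{equation}\label{eq:dissociated}
|k\cdot\delta|\geq K\qquad\text{for all non-zero }k\in\{-K,\ldots,K\}^{2m}.
\end{equation}
Indeed, at each step the inequalities that involve the new coordinate and earlier ones exclude at most $(2K+1)^{2m}$ intervals, each of length at most $2K$. Along a descending path in the tree, $-\ln\gamma_w$ increases by more than $1$ at each step. So at most $(2K+1)^{2m+1}$ words on the path are excluded. All choices can therefore be made within a depth that depends only on $K$ and $m$.

Next we choose the points, in the same way in both schemes. For $|v|=\ell-1$ pick any $\varphi_v^b\in C_{w_vb}$, and for $i\in I$ pick any $\varphi_i^1\in C_{w_i1}$. Condition (S1) then determines the remaining points, and by the nesting of the words, $\varphi_j^b\in C_{w_jb}$ for all $j$ and $b$. This gives the second part of (S2), and by \eqref{eq:gap},
\begin{equation}\label{eq:eta}
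e^{-\delta_j}\leq\eta_j\leq2e^{-\delta_j}.
\end{equation}

Let $\tau_0=1/\ln(1/\lambda_0)$. Push the uniform probability measure on $[\tau_0/2,\tau_0]$ to the torus $(\R/6^m\Z)^{2m}$ by $\tau\mapsto\tau\delta$. By \eqref{eq:dissociated}, each fixed non-trivial Fourier coefficient of the image is $O(1/K)$. So the image converges weakly to Haar measure as $K\to\infty$, and for large $K$ it gives positive mass to any prescribed non-empty open box. Hence for large $K$ there is $\tau\in[\tau_0/2,\tau_0]$ such that the integers $D_j=\lfloor\tau\delta_j\rfloor$ satisfy (D3) in both schemes.

Put $\lambda=e^{-1/\tau}\in[\lambda_0^2,\lambda_0]$. Since $e^{-\delta_j}=\lambda^{\tau\delta_j}$, the first part of (S2) follows from \eqref{eq:eta}. For non-zero $k\in\{-6,\ldots,6\}^J$ and large $K$,
\[
|k\cdot D|\geq\tau_0K/2-6m\geq G,
\]
which is (D2). In particular the non-negative integers $D_j$ are positive and distinct. Finally, $w\prec v$ implies $\delta_w<\delta_v$, and (D1) follows.
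\end{proof}

\section{Proof of Theorem \ref{thm:Rd}}\label{sec:proof}

\subsection{Choice of parameters}

We write $\varphi'$ for the linear part of an affine map. For a similarity, $\varphi'=\|\varphi\|O_\varphi$, where $\|\varphi\|$ is the contraction ratio and $O_\varphi$ is orthogonal. In this section a \emph{word} is a finite sequence of elements of $\Phi$, which we also regard as their composition. Every word maps $X$ into $X$. Let $r=\min_{\varphi\in\Phi}\|\varphi\|>0$, and rescale so that $\diam X=1$.

The affine hull of $X$ is mapped into itself by $\Phi$ and is not a point, so by irreducibility it is $\R^d$. Therefore $|f|_X=\max_{x\in X}|f(x)|$ is a norm on the space of affine maps, and there is a constant $C$ with $\|f'\|\leq C|f|_X$ for all $f$. We use this norm from now on.

Apply Lemma \ref{lem:direction} to $T=\Phi$ to obtain an affine map $f$ with $|f|_X=1$. Choose $p\in X$ such that $u=f(p)$ is a unit vector. Let $H$ be the closure of the set of orthogonal parts of words. It is a closed subsemigroup of a compact group, hence a group. By irreducibility there are $R_1,\ldots,R_d\in H$ such that the vectors $u_k=R_ku$ form a basis. Define
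\[
\Bigl\|\sum_ks_ku_k\Bigr\|_1=\sum_k|s_k|,
\]
choose $\kappa\geq1$ with $\|x\|_1\leq\kappa|x|$ for all $x$, and put $\varepsilon=1/(10\kappa)$.

The point $p$ lies in $g(X)$ for arbitrarily long words $g$. So we can fix a word $g$ with
\begin{equation}\label{eq:g}
|f(\xi)-u|\leq\varepsilon\qquad(\xi\in g(X)).
\end{equation}

There are a non-empty finite set $\Phi_1\subseteq\Phi$ and $0<c_0<1$ such that, for all $R\in H$ and $0<\rho\leq1$, some word $h$ over $\Phi_1$ satisfies
\begin{equation}\label{eq:connector}
c_0\rho\leq\|h\|\leq\rho,\qquad\|O_h-R\|\leq\varepsilon.
\end{equation}
To see this, fix one map in $\Phi$, and finitely many words whose orthogonal parts are $\varepsilon$-dense in $H$. Take a power of the fixed map with ratio in $[r\rho,\rho]$, and follow it by one of these words to correct the orthogonal part. We call such a word $h$ a \emph{connector}.

Now set
\[
q=12d,\qquad c_1=(c_0r\|g\|)^q,\qquad\lambda_0=c_1/2,\qquad A=2d+1+2\kappa,
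\]
and fix an integer
\begin{equation}\label{eq:M}
M>\frac{2A}{c_1\lambda_0^4}.
\end{equation}
Let $\ell,N$ be given by Proposition \ref{prop:game} for this $M$, and let $m=|J|$. Choose $G$ so large that
\begin{equation}\label{eq:G}
\frac{2Cqm}{r}\,\sup_{n\geq G}\,(n+1)\lambda_0^n\leq\ln(1+\varepsilon),\qquad3qm\lambda_0^G\leq1.
\end{equation}
Finally, Proposition \ref{prop:systems} gives $\lambda\in[\lambda_0^2,\lambda_0]$ and two $(\lambda,G,\varepsilon)$-systems in $\Phi$, in directions $f$ and $-f$.

\subsection{Turning a play into a sequence of words}

We play $2d$ games simultaneously, indexed by $(k,\pm)$ with $1\leq k\leq d$. The game $(k,\pm)$ uses the system in direction $\pm f$, and when we discuss a token, $D_j$, $\varphi_j^b$ and $\eta_j$ refer to the system of its game. Altogether there are $q$ tokens at each location. In each game Supplier follows Proposition \ref{prop:game}, and we play as Chooser.

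We maintain a word
\[
W=h_1\psi_1g\;h_2\psi_2g\;h_3\psi_3g\cdots,
\]
with one factor $h\psi g$ for each token introduced so far. Here $h$ is a connector, which never changes, and $\psi\in\Phi$ is the map held by the token. The \emph{prefix} of a token is the part of $W$ to the left of its $\psi$. To each bit $1$ received with label $j$ there corresponds a \emph{jump}, which replaces that token's $\psi=\varphi^0_j$ by $\varphi^1_j$. The \emph{due time} of the jump is the time at which the bit is received.

Initially $W$ is empty. Step $n$, for $n=0,1,2,\ldots$, has three parts.
\begin{enumerate}
\item Append a factor $h\varphi^0_\emptyset g$ for each of the $q$ tokens at location $n$.
\item Assign Chooser's bits at time $n$, and carry out the corresponding jumps one at a time.
\item Carry out, in advance, the jumps corresponding to Supplier's bits at time $n+G$.
\end{enumerate}
Part 3 is well defined by Proposition \ref{prop:game}(ii). Since $D_j\geq G$, nothing is due before time $G$, and a token due at time $n+G$ has already been introduced. Two times at which the same token is due differ by at least $G$, by (D2). So all jumps are carried out, and those of any one token in their correct order. By (S1), a token therefore holds $\varphi^0_j$ when its jump with label $j$ is carried out.

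It remains to specify the connectors in part 1. Suppose that $\|W\|\geq\lambda^n$ before step $n$, as is the case for $n=0$. Use \eqref{eq:connector} with $\rho=\lambda^n/\|W\|$ for the first new connector, and with $\rho=1$ for the others. Each time, choose $R=O_{\widetilde W}^{-1}R_k$, where $\widetilde W$ is the word built so far and $(k,\pm)$ is the game of the token being added. At the end of part 1, the prefix $U$ of this token then satisfies
\begin{equation}\label{eq:prefix}
c_1\lambda^n\leq\|U\|\leq\lambda^n,\qquad\|O_U-R_k\|\leq\varepsilon,
\end{equation}
and the whole word satisfies $c_1\lambda^n\leq\|W\|\leq\lambda^n$. Later jumps hardly affect these bounds.

\begin{lemma}\label{lem:distortion}
Let $U$ be an initial segment of $W$ at the end of part 1 of step $a$, and let $B$ be its linear part at that moment. At every later moment its linear part is $B(\id+E)$ for some matrix $E$ with $\|E\|\leq\varepsilon$.
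\end{lemma}

\begin{proof}
A jump with label $j$ multiplies $\psi'$ on the right by $\id+E_0$, where $\|E_0\|\leq C\eta_j/r\leq2C\lambda_0^{D_j}/r$. Conjugation by the linear part of a similarity preserves the operator norm. So if the jump takes place inside $U$, it multiplies $U'$ on the right by $\id+E_1$, with the same bound on $\|E_1\|$.

The tokens in $U$ have locations at most $a$, and the jumps still to be carried out have due times at least $a$. So those with label $j$ involve only locations in $[a-D_j,a]$, and there are at most $6(D_j+1)$ of them in each game. By \eqref{eq:G}, the norms $\|E_1\|$ of all these jumps sum to at most $\ln(1+\varepsilon)$. The product of the factors $\id+E_1$ is therefore within $\varepsilon$ of $\id$.
\end{proof}

In particular, at the end of step $n$,
\begin{equation}\label{eq:W}
\lambda^{n+1}\leq(1-\varepsilon)c_1\lambda^n\leq\|W\|\leq2\lambda^n,
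\end{equation}
so the construction can continue.

Let $x_0$ be the fixed point of some element of $\Phi_1$. We follow the point $x=W(x_0)\in X$ as $W$ changes.

\begin{lemma}\label{lem:jump}
A jump in the game $(k,\pm)$ with due time $n$ changes $x$ by $\alpha(\pm u_k+e)$, where
\[
c_1\lambda^{n+1}\leq\alpha\leq2\lambda^n,\qquad\|e\|_1\leq\tfrac12.
\]
\end{lemma}

\begin{proof}
Let the jump have label $j$, so that the token has location $a=n-D_j$. Let $U$ be its current prefix. The change in $x$ is
\[
U'\bigl(\varphi^1_j(\xi)-\varphi_j^0(\xi)\bigr)
\]
for some $\xi\in g(X)$. By (S2) and \eqref{eq:g}, we have $\varphi^1_j(\xi)-\varphi_j^0(\xi)=\eta_j(\pm u+e_0)$ with $|e_0|\leq2\varepsilon$. By \eqref{eq:prefix} and Lemma \ref{lem:distortion}, $U'=\rho O(\id+E)$, where $c_1\lambda^a\leq\rho\leq\lambda^a$, the matrix $O$ is orthogonal, $\|O-R_k\|\leq\varepsilon$ and $\|E\|\leq\varepsilon$. So the change is $\rho\eta_j(\pm u_k+e)$ with
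\[
|e|\leq\varepsilon+2\varepsilon+\varepsilon(1+2\varepsilon)\leq5\varepsilon=\frac1{2\kappa}.
\]
The bounds on $\alpha=\rho\eta_j$ follow from (S2).
\end{proof}

\subsection{Reaching every point of a ball}

Let $n_0$ be a time from which at least $M$ tokens are always offered in each game. Before time $n_0$ we give the bit $0$ to every offered token. Let $x_*$ be the resulting value of $x$ just before part 2 of step $n_0$, and let $y$ be any point with $\|y-x_*\|_1\leq A\lambda^{n_0-1}$. We show that we can play so that, for every $n\geq n_0$,
\begin{equation}\label{eq:invariant}
\|y-x\|_1\leq A\lambda^{n-1}\qquad\text{just before part 2 of step }n.
\end{equation}

Suppose that this holds for $n$. In part 2 we repeat the following as long as $\|y-x\|_1>2d\lambda^n$. Write $y-x=\sum s_ku_k$ and choose $k$ with $|s_k|>2\lambda^n$. Give the bit $1$ to a new token among those offered in the game $(k,\sgn s_k)$, and carry out its jump. In the notation of Lemma \ref{lem:jump} we have $\alpha<|s_k|$, so $\|y-x\|_1$ decreases by at least
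\[
\alpha-\alpha/2\geq c_1\lambda^{n+1}/2.
\]
By \eqref{eq:invariant} and \eqref{eq:M}, this can happen at most $2A/(c_1\lambda^2)<M$ times, so we never run out of offered tokens. We give the bit $0$ to those that remain. At the end of part 2, $\|y-x\|_1\leq2d\lambda^n$.

In part 3 there are at most $qm$ jumps, because the game, the label and the due time determine the location. By Lemma \ref{lem:jump} and \eqref{eq:G}, together they move $x$ by at most $3qm\lambda^{n+G}\leq\lambda^n$ in the norm $\|\cdot\|_1$. Part 1 of step $n+1$ moves $x$ within $W(X)$, so by \eqref{eq:W} it moves $x$ by at most $2\kappa\lambda^n$ in this norm. After it,
\[
\|y-x\|_1\leq(2d+1+2\kappa)\lambda^n=A\lambda^n,
\]
which is \eqref{eq:invariant} for $n+1$.

Let $\Phi_0\subseteq\Phi$ be the finite family consisting of $\Phi_1$, the letters of $g$, and the maps in the two systems. Its attractor $X_0\subseteq X$ contains $x_0$, and hence every value of $x$. By \eqref{eq:invariant} it contains $y$. So $X_0$ contains a neighborhood of $x_*$. This proves Theorem \ref{thm:Rd}, and with it Theorem \ref{thm:depth}(a). Theorem \ref{thm:main} follows by Lemma \ref{lem:depth}.\qed

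\begin{proof}[Proof of Corollary \ref{cor:embeddings}]
Let $\Phi_n$ be the set of similarities that map $Y$ into itself and have ratio in $[1/n,1-1/n]$. These sets are compact and increase with $n$. If their union is uncountable and contains two maps with different fixed points, then the same holds for some $\Phi_n$. The attractor of this $\Phi_n$ lies in $Y$ and contains an interval, a contradiction.
\end{proof}

\section{Families of finite depth}\label{sec:finite}

\subsection{Translations with bounded digit sum}

\begin{lemma}\label{lem:digits}
Let $B\geq2$ and $S\geq1$ be integers. Let $\Phi$ be a compact family of maps $x\mapsto x/B+\sum_{n\geq1}a_nB^{-n}$, where the $a_n$ are non-negative integers with $\sum_na_n\leq S$. Then its attractor satisfies
\[
\ubdim X\leq\limsup_{n\to\infty}\frac{\log\binom{Sn+n}{n}}{n\log B}\leq\frac{\log(e(S+1))}{\log B}.
\]
\end{lemma}

\begin{proof}
A point of $X$ has the form $\sum_{k\geq0}B^{-k}t_k$, where the $t_k$ are translation parts of maps in $\Phi$. Expanding without carrying, it equals $\sum_{n\geq1}c_nB^{-n}$ for non-negative integers $c_n$. Only $t_0,\ldots,t_{n-1}$ contribute to $c_1,\ldots,c_n$, so $c_1+\cdots+c_n\leq Sn$. There are $\binom{Sn+n}{n}$ vectors $(c_1,\ldots,c_n)$ with this property, and the rest of the series is $O(nB^{-n})$. So $X$ is covered by $O\bigl(n\binom{Sn+n}{n}\bigr)$ intervals of length $B^{-n}$.
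\end{proof}

For the family \eqref{eq:example} we have $B=5$ and $S=1$. Since $\binom{2n}{n}\leq4^n$, its attractor has dimension at most $\log4/\log5$, as claimed. To prove Theorem \ref{thm:depth}(b), we show that every set of finite depth can be coded by sequences with bounded digit sum.

\subsection{Addresses in a set of finite depth}\label{sub:addresses}

Let $T$ be as in Theorem \ref{thm:depth}(b), scaled so that $\diam T=1$, and suppose that it contains no scheme of depth $L$. We use the usual decomposition of a uniformly disconnected set into chain components, see e.g.\ \cite{DavidSemmes}. A \emph{$\rho$-chain} is a finite sequence in $T$ whose consecutive terms are at most $\rho$ apart.

\begin{lemma}\label{lem:chain}
A $\rho$-chain whose endpoints are at distance $\Delta\geq20^n\rho$ contains a scheme of depth $n$.
\end{lemma}

\begin{proof}
This is trivial for $n=0$. For $n\geq1$, follow the chain from each end until it first reaches distance at least $\Delta/20$ from that end. By induction, both sub-chains contain schemes of depth $n-1$. Since $\rho\leq\Delta/20$, each stays within $\Delta/10$ of its end. So they have diameter at most $\Delta/5$ and are at least $4\Delta/5$ apart.
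\end{proof}

Put $b=4\cdot20^L$. A \emph{cell of level $n$} is a class of the equivalence relation of being joined by a $b^{-n}$-chain. Distinct cells of level $n$ are at least $b^{-n}$ apart, and by Lemma \ref{lem:chain} each has diameter at most $b^{-n+1}/4$. The cells form a tree with root $T$, in which the children of a cell are the cells of the next level that it contains. By a volume estimate, the number of children is bounded by some integer $h$.

Define the \emph{rank} of a cell $P$ to be the supremum of the $n$ for which there are descendants $P_w$ of $P$, $w\in\{0,1\}^{\leq n}$, such that $P_{w0}$ and $P_{w1}$ descend from distinct children of $P_w$. Here a cell counts as its own descendant. (This is the Horton--Strahler number.)

A cell of rank at least $2n$ contains a scheme of depth $n$. Indeed, let $n\geq1$ and let $P_\emptyset$ have level $k$. Then $P_{00}$ and $P_{10}$ are at least $b^{-k-1}$ apart, have diameter at most $b^{-k-1}/4$, and have rank at least $2n-2$, so the claim follows by induction. Hence all ranks are less than $2L$.

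Number the children of each cell by distinct digits from $\{0,\ldots,h\}$, giving the digit $0$ to a child of maximal rank. No child has larger rank than its parent. A child with a non-zero digit has smaller rank than its parent, because two children of rank at least $n$ give the parent rank at least $n+1$. So the \emph{address} of a point of $T$, that is, the sequence of digits of its cells of levels $1,2,\ldots$, has at most $2L$ non-zero terms. Distinct points have distinct addresses, and if the addresses of $x$ and $y$ first differ in place $n$, then
\begin{equation}\label{eq:address}
b^{-n}\leq|x-y|\leq b^{-n+2}.
\end{equation}
In particular a cell has at most $(nh+1)^{2L}$ descendants $n$ levels below it. So $T$ has Assouad dimension zero, which justifies the remark before Theorem \ref{thm:depth}.

\subsection{Proof of Theorem \ref{thm:depth}(b)}

Let $s$ be a large integer, and put $B=b^s$ and $p=(sh+1)^{2L}$. We may assume $p\leq B/2$. Cut each address into blocks of length $s$. At most $p$ different blocks occur. Number them by distinct integers in $[0,p)$, giving $0$ to the zero block. Let $a_n(x)$ be the number of the $n$-th block of the address of $x$, and set
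\[
t(x)=\sum_{n\geq1}a_n(x)B^{-n}.
\]
If the sequences $(a_n(x))$ and $(a_n(y))$ first differ in place $n$, then
\[
\tfrac12B^{-n}\leq|t(x)-t(y)|\leq B^{-n+1}.
\]
By \eqref{eq:address}, $t$ is bi-Lipschitz. So the family $\Phi=\{z\mapsto z/B+t(x)\,:\,x\in T\}$ is bi-Lipschitz equivalent to $T$. Its attractor is not a point, since $t$ is not constant. Finally $\sum_na_n(x)\leq2Lp$, and Lemma \ref{lem:digits} gives
\[
\ubdim X\leq\frac{\log\bigl(e(2L(sh+1)^{2L}+1)\bigr)}{s\log b},
\]
which tends to $0$ as $s\to\infty$.\qed

\section{Two remaining questions}\label{sec:open}

Problem 3 of \cite{Hochman} concerns positive-dimensional compact families of real-analytic contractions, and we have not settled it. The game does not depend on the maps being affine. Lemma \ref{lem:direction}, however, uses the compactness of the unit sphere, and it is what allows a single word $g$ to serve every level of a scheme. In an infinite-dimensional family the size of a jump may depend strongly on the maps to its right, and then due times are no longer determined by locations and labels.

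Our proof also chooses the maps adaptively, so it does not address the regularity of stationary measures.

\begin{problem}
Let $\nu$ be a compactly supported probability measure on $\mathcal{S}$ whose support has no common fixed point. Suppose that for some $\alpha>0$ every ball of radius $\rho$ has $\nu$-measure $O(\rho^\alpha)$. Is the $\nu$-stationary measure on $\R$ absolutely continuous?
\end{problem}

It has entropy dimension one by \cite{Hochman}, and a smooth density when $\alpha>1$ by \cite{CPS}.

\end{document}
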